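\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=25mm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\newtheorem{question}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\F{\mathbb F}
\def\e{\mathbf e}
\def\m{\mathfrak m}
\def\eps{\varepsilon}
\newcommand{\halg}{h_{alg}}
\newcommand{\Halg}{H_{alg}}
\DeclareMathOperator{\hT}{ht}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\rcp}{rcp}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rad}{rad}
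\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{A Bridge Theorem for twisted group algebras\\ and the entropy of noncommutative toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We define an algebraic entropy for actions on abelian groups that preserve an alternating bicharacter, and prove that it equals Voiculescu's topological entropy of the induced action on the twisted group $C^*$-algebra. This noncommutative Bridge Theorem holds for every endomorphism of an abelian group, and for actions of cancellative right amenable monoids on torsion abelian groups.

It determines the topological entropy of all noncommutative toral automorphisms. A hyperbolic matrix in $\mathrm{SL}_2(\Z)$ with spectral radius $\lambda$ acts on the rotation algebra $A_\vartheta$ with entropy $(1-1/\mu)\log\lambda$, where $\mu$ is the irrationality exponent of $\vartheta$. It follows that topological entropy is not additive under tensor products.
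\end{abstract}

\noindent 2020 Mathematics Subject Classification: {\sl Primary 46L55, 20K30; Secondary 37B40, 11J82, 43A07.}

\noindent Keywords: {\sl algebraic entropy, topological entropy, Bridge Theorem, amenable monoid, noncommutative torus, irrationality exponent.}

\section{Introduction}

An action $S\overset{\alpha}{\curvearrowright}A$ of a monoid on a discrete abelian group by endomorphisms has two entropies. The algebraic entropy $\halg(\alpha)$, which goes back to \cite{AKM,W,P}, is the growth rate of the trajectories
$$T_F(X)=\sum_{s\in F}\alpha(s)(X)$$
of finite sets $X\subseteq A$. The other is the topological entropy of the dual action on the compact group $\widehat A$. The Bridge Theorem says that they agree. Weiss \cite{W} proved it for endomorphisms of torsion groups, and Peters \cite{P} for automorphisms of countable groups. Dikranjan, Fornasiero and Giordano Bruno \cite{DFG} proved it for cancellative amenable monoids acting on torsion groups, and conjectured that torsion is not needed. This was confirmed by Dikranjan, Giordano Bruno and Virili \cite{DGV}.

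The algebra $C(\widehat A)$ is the commutative member of a family. Each alternating bicharacter $\theta\colon A\times A\to\T$ defines a $C^*$-algebra $C^*(A,\theta)$, generated by unitaries with $u_au_b=\theta(a,b)u_bu_a$. For $A=\Z^d$ these are the noncommutative tori, and for elementary abelian $2$-groups they include the algebras of spin systems. An endomorphism of $A$ preserving $\theta$ induces an endomorphism of $C^*(A,\theta)$. The best known examples are the quantized cat maps \cite{BNS} and the binary shifts \cite{GS}.

Voiculescu \cite{Vo} extended topological entropy to nuclear $C^*$-algebras; we denote his invariant by $\hT$. Noncommutative toral automorphisms were among his first examples, and he bounded their entropy above by the classical value. Kerr and Li \cite{KL} bounded it below by half that value. Thus, for a hyperbolic matrix with spectral radius $\lambda$ acting on a rotation algebra $A_\vartheta$,
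\begin{equation}\label{known}
\tfrac12\log\lambda\le \hT\le\log\lambda .
\end{equation}
To our knowledge, the exact value has not been found for any irrational $\vartheta$. The entropy of Connes, Narnhofer and Thirring does not decide the matter, since it vanishes for almost every $\vartheta$ \cite{NT}. We refer to \cite{NS} for an account of these examples.

\medskip
We show that the answer is again an algebraic entropy. Next to the trajectory $T_F(X)$ one has to count its \emph{approximate center}
\begin{equation}\label{center}
Z_F(X)=\{b\in T_F(X): |\theta(b,a)-1|\le1\text{ for every }a\in T_F(X)\}.
\end{equation}
In \S\ref{alg} we define $\halg(\alpha,\theta)$ as the growth rate of the geometric mean $(|T_F(X)|\,|Z_F(X)|)^{1/2}$. For $\theta=1$ it is $\halg(\alpha)$. The main result, proved in \S\ref{bridge}, is the following.

\begin{theorem}[Bridge Theorem]\label{BT}
Let $S\overset{\alpha}{\curvearrowright}A$ be an action of a countably infinite cancellative right amenable monoid on an abelian group, preserving an alternating bicharacter $\theta$. Let $\alpha^\theta$ be a quantization of $\alpha$ on $C^*(A,\theta)$. If $S=\N$, or if $A$ is torsion, then
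$$\hT(\alpha^\theta)=\halg(\alpha,\theta).$$
\end{theorem}

In \S\ref{comp} we evaluate the right-hand side. For rotation algebras it depends on the arithmetic of the angle. Recall that the \emph{irrationality exponent} $\mu(\vartheta)\in[2,\infty]$ of an irrational $\vartheta$ is the supremum of the $\mu$ such that $|\vartheta-p/q|<q^{-\mu}$ for infinitely many fractions $p/q$. For rational $\vartheta$ we put $\mu(\vartheta)=\infty$.

\begin{theorem}\label{cat}
Let $M\in\mathrm{SL}_2(\Z)$ have spectral radius $\lambda>1$, and let $\alpha_{M,\vartheta}$ be the induced automorphism of the rotation algebra $A_\vartheta$. Then
$$\hT(\alpha_{M,\vartheta})=\Big(1-\frac1{\mu(\vartheta)}\Big)\log\lambda .$$
\end{theorem}

So the lower bound in \eqref{known} is attained for almost every $\vartheta$ and, by Roth's theorem, for every algebraic irrational $\vartheta$. The upper bound is attained exactly by the rational and the Liouville numbers, and every intermediate value occurs.

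Voiculescu \cite{Vo} proved that $\hT$ is subadditive under tensor products. The inequality can be strict, even for simple algebras.

\begin{corollary}\label{tensor}
For $M$ as above there are irrational $\vartheta_1,\vartheta_2$ such that
$$\hT(\alpha_{M,\vartheta_1})=\hT(\alpha_{M,\vartheta_2})=\log\lambda\quad\text{and}\quad\hT(\alpha_{M,\vartheta_1}\otimes\alpha_{M,\vartheta_2})=\tfrac32\log\lambda .$$
\end{corollary}

After the background in \S\ref{back}, the main work is done in \S\ref{static}, which involves no dynamics. There we estimate from both sides the size of a matrix algebra that approximates a given ball of $C^*(A,\theta)$. For the upper bound we move $\theta$ to a nearby rational bicharacter, chosen by reduction theory for the orthogonal group $O(d,d)$. For the lower bound we average an arbitrary approximation over $\widehat A$ and test it on one positive element.

Several ingredients come from elsewhere. The group $O(d,d;\Z)$ was brought into the theory of noncommutative tori by Rieffel and Schwarz \cite{RS}. Changing $\theta$ by means of the Weyl relations is an idea of Haagerup and R\o rdam \cite{HR}. Tensoring with the conjugate algebra is the device of \cite{NST,KL}. The averaging in Lemma~\ref{twirl} and the map $\Pi$ in Proposition~\ref{upper} are versions of twirling and teleportation from quantum information theory (see \cite{BDSW}).

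\subsubsection*{Notation and terminology}

For an abelian group $A$, we write $t(A)$ for its torsion subgroup. Integrals over $\widehat A$ are taken against the Haar probability measure, unless another measure is shown. We let $\mathcal P(A)$ be the family of finite symmetric subsets of $A$ containing $0$, and $X_k=X+\dots+X$ ($k$ summands).

Throughout, $S$ is a countably infinite cancellative right amenable monoid with a fixed right F\o lner sequence $(F_n)$; in particular $|F_n|\to\infty$. For $S=\N$ we take $F_n=\{0,\dots,n-1\}$. As in \cite{DFG},
$$\Halg(\alpha,X)=\lim_n\frac{\log|T_{F_n}(X)|}{|F_n|},\qquad \halg(\alpha)=\sup_{X\in\mathcal P(A)}\Halg(\alpha,X),$$
and we write $\ent(\alpha)$ for $\halg(\alpha)$ when $A$ is torsion.

We abbreviate ``unital completely positive'' to \emph{ucp}. The \emph{rank} of $\bigoplus_j M_{d_j}(\mathbb C)$ is $\sum_j d_j$.

\section{Background on twisted group algebras and their entropy}\label{back}

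\subsection{Twisted group algebras}

A bicharacter $\theta\colon A\times A\to\T$ is \emph{alternating} if $\theta(a,a)=1$ for all $a$. Its \emph{radical} is $\rad\theta=\{b:\theta(b,\cdot)=1\}$. Every alternating bicharacter is the commutator $c(a,b)/c(b,a)$ of a normalized $2$-cocycle $c$, and two cocycles with the same commutator are cohomologous \cite{Kl}. So the universal $C^*$-algebra generated by unitaries with $u_au_b=c(a,b)u_{a+b}$ depends only on $\theta$. We denote it by $C^*(A,\theta)$, and use the following standard facts.

\begin{enumerate}[(a)]
\item The algebra is nuclear, and has a trace $\tau$ for which the $u_a$ are orthonormal.
\item The group $\widehat A$ acts by $\gamma_\chi(u_a)=\chi(a)u_a$, and $\int\gamma_\chi(x)\,d\chi=\tau(x)1$.
\item For $B\le A$, there is a conditional expectation onto the subalgebra $C^*(B,\theta)$.
\item The complex conjugate algebra is $C^*(A,\bar\theta)$, with generators $\bar u_a$. Tensor products correspond to direct sums of groups and bicharacters.
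\item If $R=\rad\theta$ has finite index, the irreducible representations have dimension $[A:R]^{1/2}$, and the characters of $A$ trivial on $R$ are the $\theta(b,\cdot)$ with $b\in A$.
\end{enumerate}

The rotation algebra $A_\vartheta$ is $C^*(\Z^2,\theta)$ with $\theta(a,b)=\exp(2\pi i\vartheta\det(a,b))$.

\subsection{Topological entropy of quantized actions}

Let $S\overset{\alpha}{\curvearrowright}A$ preserve $\theta$. A \emph{quantization} of $\alpha$ is an action $\alpha^\theta$ of $S$ on $\mathcal A=C^*(A,\theta)$ by unital $*$-endomorphisms such that $\alpha^\theta(s)(u_a)\in\T u_{\alpha(s)(a)}$ for all $s$ and $a$. For $S=\N$ a quantization always exists, by the uniqueness of the cocycle.

For a finite $\omega\subseteq\mathcal A$ and $\delta>0$, let $\rcp(\omega,\delta)$ be the least rank of a finite-dimensional $C^*$-algebra $D$ admitting ucp maps $\Phi\colon\mathcal A\to D$ and $\Psi\colon D\to\mathcal A$ with $\|\Psi\Phi(x)-x\|<\delta$ for all $x\in\omega$.

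\begin{definition}[see \cite{Vo}]
The \emph{topological entropy} of $\alpha^\theta$ is
$$\hT(\alpha^\theta)=\sup_{\omega,\delta}\ \limsup_n\frac1{|F_n|}\log\rcp\Big(\bigcup_{s\in F_n}\alpha^\theta(s)(\omega),\delta\Big).$$
\end{definition}

For commutative algebras this is the usual topological entropy \cite{Vo}.

For a finite $\Omega\subseteq A$ write $\rcp(\Omega,\delta)=\rcp(\{u_a:a\in\Omega\},\delta)$. By (c), this number can be computed in $C^*(\langle\Omega\rangle,\theta)$. For $X\in\mathcal P(A)$ put
\begin{equation}\label{Omega}
\Omega_n=\bigcup_{s\in F_n}\alpha(s)(X),\qquad \hT(\alpha^\theta,X)=\sup_{\delta>0}\limsup_n\frac{\log\rcp(\Omega_n,\delta)}{|F_n|}.
\end{equation}
This quantity is increasing in $X$. The $u_a$ span a dense subspace, and the maps $\alpha^\theta(s)$ and $\Psi\Phi$ are linear contractions. Hence
\begin{equation}\label{KS}
\hT(\alpha^\theta)=\sup_{X\in\mathcal P(A)}\hT(\alpha^\theta,X).
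\end{equation}

\section{The completely positive rank of a normed group}\label{static}

Fix an integer $r\ge1$. We write $x\lesssim y$ if $x\le Cy$ with $C$ depending only on $r$, and $x\asymp y$ if $x\lesssim y\lesssim x$.

In this section $B$ is a finitely generated abelian group of free-rank $d\le r$, with an alternating bicharacter $\theta$. The space $V=B\otimes\R$ carries a Euclidean norm, and $V^*$ carries the dual norm. We denote the map $B\to V$ by $b\mapsto\bar b$. For $\xi\in V^*$, let $\e(\xi)$ be the character $a\mapsto\exp(2\pi i\xi(\bar a))$. The characters of this form are exactly those trivial on $t(B)$.

\subsection{The lattice of almost central elements}

Consider the group
$$\Lambda=\{(b,\xi)\in B\times V^*:\theta(b,\cdot)=\e(\xi)\}.$$
Thus $\xi$ measures how far $u_b$ is from being central. For $t>0$ define the finite sets
$$B(t)=\{b\in B:\|\bar b\|\le t\},\qquad\Lambda(t)=\{(b,\xi)\in\Lambda:\|\bar b\|^2+\|\xi\|^2\le t^2\},$$
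and put
\begin{equation}\label{defm}
\m=\big(|B(1)|\,|\Lambda(1)|\big)^{1/2}.
\end{equation}
Covering a ball of radius $t'\ge t$ by balls of radius $t/2$ gives
\begin{equation}\label{doubling}
|B(t')|\le(1+4t'/t)^{r}|B(t)|,\qquad|\Lambda(t')|\le(1+4t'/t)^{2r}|\Lambda(t)|.
\end{equation}
So a change of the norm by a bounded factor changes $\m$ by a bounded factor.

Give $V\times V^*$ the symmetric form $[(v,\xi),(v',\xi')]=\xi(v')+\xi'(v)$, of signature $(d,d)$. The map $\Lambda\to V\times V^*$ has kernel isomorphic to $R_0=t(B)\cap\rad\theta$. Denote its image by $\bar\Lambda$.

\begin{lemma}\label{selfdual}
The group $\bar\Lambda$ is an even self-dual lattice in $V\times V^*$.
\end{lemma}
\begin{proof}
The identities $\theta(b,b')\theta(b',b)=1$ and $\theta(b,b)=1$ show that the form is integral and even on $\bar\Lambda$. It remains to see that $\bar\Lambda$ is a lattice of covolume one.

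Let $B_1=\{b:\theta(b,t(B))=1\}$ and $t_1=B_1\cap t(B)$. The pairing $\theta$ between $B/B_1$ and $t(B)/R_0$ is nondegenerate, so $[B:B_1]=[t(B):R_0]$. The projection of $\bar\Lambda$ to $V$ is $\bar B_1$, whose index in $\bar B$ is
$$[B:B_1+t(B)]=\frac{[B:B_1]}{[t(B):t_1]}=[t_1:R_0].$$
The kernel of this projection consists of the $\xi$ such that $\e(\xi)=\theta(b,\cdot)$ for some $b\in t_1$. It contains $\Hom(B,\Z)$ with index $[t_1:R_0]$. Hence $\bar\Lambda$ has the same covolume as $\bar B\times\Hom(B,\Z)$, which is one.
\end{proof}

The next lemma plays the role of continued fractions in arbitrary dimension.

\begin{lemma}\label{rational}
There is an alternating bilinear form $\beta\colon V\times V\to\R$ with $\|\beta\|\lesssim1$ such that:
\begin{enumerate}[(a)]
\item the radical $R$ of $\theta'(a,b)=\theta(a,b)\exp(-2\pi i\beta(\bar a,\bar b))$ has finite index in $B$;
\item $\widehat R$ is covered by $N$ translates of $\{\e(\xi)|_R:\|\xi\|\le1\}$, where $N\,[B:R]^{1/2}\lesssim\m$.
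\end{enumerate}
\end{lemma}
\begin{proof}
Identify $V\times V^*$ with $\R^{2d}$ by an orthonormal basis $v_1,\dots,v_d$ and its dual basis $v_1^*,\dots,v_d^*$. All even self-dual lattices of signature $(d,d)$ are isomorphic \cite[Chapter V]{Se}, so $\bar\Lambda$ is the image of $\Z^{2d}$ under an element of $O(d,d)$. Reduction theory \cite[\S\S12--13]{Bo} gives
$$O(d,d)=\mathcal C\cdot\mathcal D\cdot\Xi\cdot O(d,d;\Z),$$
where $\mathcal C\subseteq O(d,d)$ is compact, $\Xi\subseteq O(d,d;\Q)$ is finite, and $\mathcal D$ is the group of positive diagonal matrices in $O(d,d)$. So there are $g\in\mathcal C$, numbers $t_i>0$ and a positive integer $L\lesssim1$ such that
$$L\Gamma\subseteq\bar\Lambda\subseteq L^{-1}\Gamma,\qquad\text{where }\ \Gamma=g\Big(\bigoplus_i\Z\,t_iv_i\oplus\Z\,t_i^{-1}v_i^*\Big).$$
After enlarging $\mathcal C$ by the exchanges $v_i\leftrightarrow v_i^*$, we may assume that every $t_i\le1$. Then
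\begin{equation}\label{sizeL}
|\Lambda(1)|\asymp|R_0|\prod_it_i^{-1}.
\end{equation}

For $I\subseteq\{1,\dots,d\}$, let $E_I$ be spanned by the $v_i$ with $i\in I$ and the $v_i^*$ with $i\notin I$. Every totally isotropic subspace $W$ meets some $E_I$ trivially. Indeed, choose $I$ so that the $v_i$, $i\in I$, span a complement of $W\cap V$ in $V$. If $(v,\xi)\in W\cap E_I$, then $\xi$ vanishes on $W\cap V$ and on that complement. So $\xi=0$, and then $v=0$.

Apply this to $W=g^{-1}V^*$. For some $I$, the totally isotropic space $gE_I$ is the graph of a map $v\mapsto\beta(v,\cdot)$ with $\beta$ alternating. The least possible $\|\beta\|$ is a finite upper semicontinuous function of $g$. It is therefore bounded on $\mathcal C$, and we may take $\|\beta\|\lesssim1$.

By definition $R=\{b:(b,\beta(\bar b,\cdot))\in\Lambda\}$. So $t(R)=R_0$, and $\bar R$ is the projection of $\bar\Lambda\cap gE_I$ to $V$. Put $s_i=t_i$ for $i\in I$ and $s_i=t_i^{-1}$ otherwise. Then $\bar R$ lies between $L\Gamma'$ and $L^{-1}\Gamma'$, where $\Gamma'$ is the image of $\bigoplus_is_i\Z$ under a linear isomorphism of bounded distortion. This proves (a), and gives
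$$[B:R]=\frac{|t(B)|}{|R_0|}\cdot\frac{\covol\bar R}{\covol\bar B}\asymp\frac{|t(B)|}{|R_0|\covol\bar B}\prod_is_i .$$
The group $\widehat R$ has $|R_0|$ components, each a translate of the quotient of $V^*$ by the dual lattice of $\bar R$. So we can take $N\lesssim|R_0|\prod_{i\in I}t_i^{-1}$. By \eqref{sizeL},
$$N^2[B:R]\lesssim\frac{|t(B)|}{\covol\bar B}\,|R_0|\prod_it_i^{-1}\lesssim|B(1)|\,|\Lambda(1)|.$$
The last step uses $|t(B)|/\covol\bar B\lesssim|B(1)|$, which follows by averaging over the translates of the ball of radius $1/2$.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{upper}
There is $C=C(r)$ such that $\rcp(B(\delta/C),\delta)\le C\m$ for every $\delta\in(0,1)$.
\end{proposition}
\begin{proof}
Take $\beta$, $\theta'$, $R$ and $N$ from Lemma~\ref{rational}. Let $\mathcal A=C^*(B,\theta)$, and let $\mathcal A'=C^*(B,\theta')$ with generators $u'_a$. Choose the cocycle of $\mathcal A$ to be that of $\mathcal A'$ multiplied by $\exp(\pi i\beta)$.

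\smallskip
\noindent{\bf Step 1: passing between $\mathcal A$ and $\mathcal A'$.}
Split $V$ orthogonally into the kernel of $\beta$ and planes on which $\beta$ is $b_j$ times the area form, with $|b_j|\le\|\beta\|$. The tensor product of the Schr\"odinger representations of these planes gives unitaries $W(v)$ with
$$W(v)W(v')=\exp(\pi i\beta(v,v'))W(v+v').$$
If $P_j$ is the projection onto the $j$-th plane, the vacuum state takes at $W(v)$ the value
$$\sigma(v)=\exp\Big(-\frac\pi2\sum_j|b_j|\,\|P_jv\|^2\Big),\qquad\text{so that}\quad 0\le1-\sigma(v)\lesssim\|v\|^2 .$$
Compose the $*$-homomorphism $u_a\mapsto u_a'\otimes W(\bar a)$ with the vacuum state on the second factor. This gives a ucp map $\Theta_1\colon\mathcal A\to\mathcal A'$ with $\Theta_1(u_a)=\sigma(\bar a)u'_a$. Using $-\beta$ we get a ucp map $\Theta_2\colon\mathcal A'\to\mathcal A$ with $\Theta_2(u'_a)=\sigma(\bar a)u_a$.

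\smallskip
\noindent{\bf Step 2: recovering $\mathcal A'$ from its representations.}
Let $\pi$ be an irreducible representation of $\mathcal A'$. It has dimension $q=[B:R]^{1/2}$. For a non-empty finite $Y\subseteq B$ and $\chi\in\widehat B$ put
$$K_\chi=|Y|^{-1/2}\sum_{b\in Y}\chi(b)\,\pi(u'_b)\otimes u_b'^*\in M_q\otimes\mathcal A'.$$
With $\tr$ the normalized trace of $M_q$, define a completely positive map
$$\Pi\colon L^\infty(\widehat B,M_q)\to\mathcal A',\qquad\Pi(y)=\int(\tr\otimes\mathrm{id})\big(K_\chi^*(y(\chi)\otimes1)K_\chi\big)\,d\chi .$$
Let $y_a(\chi)=\chi(a)\pi(u'_a)$. In the expansion of $\Pi(y_a)$ as a sum over $(b',b)\in Y\times Y$, integration leaves only the terms with $b'=a+b$. In such a term $u_{b'}'^*u'_au'_b$ is a scalar, and its product with $u'_{b'}u_b'^*$ is $u'_a$. Hence
\begin{equation}\label{tele}
\Pi(y_a)=\frac{|Y\cap(a+Y)|}{|Y|}\,u'_a .
\end{equation}
In particular $\Pi$ is unital.

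\smallskip
\noindent{\bf Step 3: using only $N$ representations.}
By Lemma~\ref{rational}(b) there are $\chi_1,\dots,\chi_N\in\widehat B$ such that every $\chi\in\widehat B$ can be written as
$$\chi=\chi_j\cdot\theta'(b,\cdot)\cdot\e(\xi),\qquad\|\xi\|\le1,$$
with $b$ in a fixed transversal of $R$. Choose $j=j(\chi)$ and $b=b(\chi)$ as Borel functions. Let $D=M_q^{\oplus N}$, and define unital $*$-homomorphisms $\Phi\colon\mathcal A'\to D$ and $J\colon D\to L^\infty(\widehat B,M_q)$ by
$$\Phi(x)=\big(\pi(\gamma_{\chi_j}x)\big)_j,\qquad J\big((x_j)_j\big)(\chi)=\pi(u'_{b(\chi)})\,x_{j(\chi)}\,\pi(u'_{b(\chi)})^*.$$
Then $J\Phi(u'_a)(\chi)=\chi_j(a)\theta'(b,a)\pi(u'_a)$, so $\|J\Phi(u'_a)-y_a\|\le2\pi\|\bar a\|$.

Choose $Y$ so that the coefficient in \eqref{tele} exceeds $1-\delta/2$ for all $a\in B(1)$. For these $a$,
$$\|\Theta_2\Pi J\Phi\Theta_1(u_a)-u_a\|<2(1-\sigma(\bar a))+2\pi\|\bar a\|+\delta/2 .$$
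This is less than $\delta$ when $\|\bar a\|\le\delta/C$ and $C$ is large. Finally, $\rank D=Nq\lesssim\m$.
\end{proof}

\subsection{The lower bound}

The first lemma attaches to every approximation a probability measure on $\widehat B$, which describes its error. It does not involve the norm or the free-rank of $B$.

\begin{lemma}\label{twirl}
Let $\mathcal A=C^*(B,\theta)$, let $D$ be finite-dimensional, and let $\Phi\colon\mathcal A\to D$ and $\Psi\colon D\to\mathcal A$ be ucp maps.
\begin{enumerate}[(a)]
\item There is a probability measure $\nu$ on $\widehat B$ with $\int\chi(a)\,d\nu(\chi)=\tau(u_a^*\Psi\Phi(u_a))$ for all $a\in B$.
\item Let $p=\sum_ap_au_a$ be a positive element with finitely many terms and $\tau(p)=1$. Then the function
$$\kappa_p(\chi)=\tau(p\,\gamma_\chi(p))=\sum_a|p_a|^2\chi(a)$$
is non-negative, and $\rank D\ge\int\kappa_p(\chi\chi_0^{-1})\,d\nu(\chi)$ for every $\chi_0\in\widehat B$.
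\end{enumerate}
\end{lemma}
\begin{proof}
(a) Put $w(a)=\tau(u_a^*\Psi\Phi(u_a))$. The ucp map $\Theta=\int\gamma_\chi^{-1}\Psi\Phi\gamma_\chi\,d\chi$ sends $u_a$ to $w(a)u_a$. So the finite matrices $[w(a-b)u_au_b^*]_{a,b}$ are positive. Conjugating by the diagonal matrix with entries $u_a^*$ shows that $w$ is positive definite. Bochner's theorem gives $\nu$, and then $\Theta=\int\gamma_\chi\,d\nu(\chi)$.

(b) The trace of a product of two positive elements is non-negative, so $\kappa_p\ge0$. Let $\Tr$ be the trace of $D$ with value $1$ on minimal projections. Every state of $D$ is dominated by $\Tr$, and this applies to $y\mapsto\tau(\gamma_{\chi\chi_0}(p)\Psi(y))$. Therefore
\begin{align*}
\int\kappa_p(\chi\chi_0^{-1})\,d\nu(\chi)=\tau\big(\gamma_{\chi_0}(p)\Theta(p)\big)&=\int\tau\big(\gamma_{\chi\chi_0}(p)\,\Psi\Phi(\gamma_\chi p)\big)\,d\chi\\
&\le\int\Tr\Phi(\gamma_\chi p)\,d\chi=\Tr(1)=\rank D.\qedhere
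\end{align*}
\end{proof}

We call $\nu$ the \emph{error measure} of $(\Phi,\Psi)$. We shall apply the lemma to the maps $\Phi\otimes\bar\Phi$ and $\Psi\otimes\bar\Psi$ on $\mathcal A\otimes\bar{\mathcal A}=C^*(B\times B,\theta\oplus\bar\theta)$. They pass through an algebra of rank $(\rank D)^2$. Their error measure is $\nu\times\bar\nu$, where $\bar\nu$ is the image of $\nu$ under inversion.

\begin{proposition}\label{lower}
Assume that $B(1)$ generates $B$, and let $\mathcal U=\{\e(\xi):\|\xi\|\le1/12\}$. For $\Phi$, $\Psi$, $D$ and $\nu$ as in Lemma~\ref{twirl}, and every $\chi_0\in\widehat B$,
$$\m\cdot\nu(\chi_0\mathcal U)\lesssim\rank D .$$
\end{proposition}
\begin{proof}
Let $\rho=1/5$, and let $\Lambda_0$ be the subgroup generated by $\Lambda(\rho)$. On $\Lambda(\rho)$ the form $[\,,]$ takes integer values of modulus less than $1$. So it vanishes on $\Lambda_0$. Consider
$$\iota\colon B\times\Lambda_0\to B\times B,\qquad\iota(a,(b,\xi))=(a+b,a).$$
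For $\ell=(a,(b,\xi))$ and $\ell'=(a',(b',\xi'))$ we have
$$(\theta\oplus\bar\theta)(\iota\ell,\iota\ell')=\theta(b,a')\theta(a,b')\theta(b,b')=\exp(2\pi i\,\eta(\ell,\ell')),$$
where $\eta(\ell,\ell')=\xi(\bar a')-\xi'(\bar a)+\xi(\bar b')$. This real form is alternating, because $[\,,]$ vanishes on $\Lambda_0$. By the uniqueness of the cocycle, there are scalar multiples $U_\ell$ of $u_{a+b}\otimes\bar u_a$ such that
$$U_\ell U_{\ell'}=\exp(\pi i\,\eta(\ell,\ell'))\,U_{\ell+\ell'}.$$

Let $P=B(\rho)\times\Lambda(\rho)$. By \eqref{doubling}, $|P-P|\asymp|P|\asymp\m^2$. The kernel of $\iota$ consists of elements $(0,(0,\xi))$ with $\xi\in\Hom(B,\Z)$. A non-zero such $\xi$ has $\|\xi\|\ge1>4\rho$, since $B(1)$ generates $B$. Hence $\iota$ is injective on $P-P$, and the $U_\ell$ with $\ell\in P-P$ are orthonormal. Put $x=\sum_{\ell\in P}U_\ell$ and
$$p=\frac{xx^*}{|P|}=\frac1{|P|}\sum_{\ell,\ell'\in P}\exp(-\pi i\,\eta(\ell,\ell'))\,U_{\ell-\ell'} .$$
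Then $p\ge0$ and $\tau(p)=1$. On $P\times P$ we have $|\eta|\le3\rho^2<1/3$, so each exponential has real part at least $1/2$. The coefficients of $p$ in the basis $(U_\ell)_{\ell\in P-P}$ thus have a sum with real part at least $|P|/2$. By the Cauchy--Schwarz inequality,
$$\tau(p^2)\ge\frac{|P|^2}{4|P-P|}\asymp\m^2 .$$

The element $p$ is supported in $B(1)\times B(1)$, and every character in $\mathcal U\times\mathcal U$ has real part at least $1/2$ there. So $\kappa_p\ge\tau(p^2)/2$ on $\mathcal U\times\mathcal U$. Lemma~\ref{twirl}(b), applied on $\mathcal A\otimes\bar{\mathcal A}$ with the character $(\chi_0,\chi_0^{-1})$, gives
$$(\rank D)^2\ge\tfrac12\,\tau(p^2)\,\nu(\chi_0\mathcal U)^2 .\qedhere$$
\end{proof}

\section{Algebraic entropy for twisted actions}\label{alg}

\subsection{Definitions}

Let $S\overset{\alpha}{\curvearrowright}A$ preserve the alternating bicharacter $\theta$, and recall $Z_F(X)$ from \eqref{center}.

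\begin{definition}
For $X\in\mathcal P(A)$, let
$$\Halg(\alpha,\theta,X)=\limsup_{k\to\infty}\ \limsup_{n\to\infty}\frac{\log\big(|T_{F_n}(X_k)|\,|Z_{F_n}(X_k)|\big)}{2|F_n|}.$$
The \emph{algebraic entropy of $(\alpha,\theta)$} is $\halg(\alpha,\theta)=\sup\{\Halg(\alpha,\theta,X):X\in\mathcal P(A)\}$.
\end{definition}

Since $\{0\}\subseteq Z_F(X)\subseteq T_F(X)$, we have
$$\tfrac12\halg(\alpha)\le\halg(\alpha,\theta)\le\halg(\alpha),$$
with equality on the right when $\theta=1$. If $X$ is a finite subgroup, then $X_k=X$, and $Z_F(X)$ is the radical of the restriction of $\theta$ to the subgroup $T_F(X)$.

\subsection{Tame subsets}

Fix $X\in\mathcal P(A)$. Let $\Omega_n$ be as in \eqref{Omega}, and put $B_n=\langle\Omega_n\rangle$ and $V_n=B_n\otimes\R$. To apply \S\ref{static} we need to compare trajectories with balls of $B_n$.

\begin{definition}
The set $X$ is \emph{tame} if there are positive integers $r$ and $k_0$ such that, for all large $n$, the free-rank of $B_n$ is at most $r$ and the following hold.
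\begin{enumerate}[(T1)]
\item If $b\in B_n$ and $\bar b\in\conv\bar\Omega_n$, then $b\in T_{F_n}(X_{k_0})$.
\item If $\chi\in\widehat{B_n}$ and $\chi(a)=\exp(2\pi iy_a)$ with $|y_a|\le1/k_0$ for all $a\in\Omega_n$, then $\chi=\e(\xi)$ for some $\xi\in V_n^*$ with $\xi(\bar a)=y_a$ for all $a\in\Omega_n$.
\end{enumerate}
\end{definition}

Both conditions persist when $k_0$ is increased, so we always take $k_0\ge2$.

\begin{lemma}\label{tame}
\begin{enumerate}[(a)]
\item If $A$ is torsion, then $X$ is tame.
\item If $S=\N$ and $\phi=\alpha(1)$, then either $X$ is tame, or the elements $x,\phi(x),\phi^2(x),\dots$ are linearly independent over $\Z$ for some $x\in X$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $k_0$ larger than the exponent of $\langle X\rangle$ and such that $X_{k_0}=\langle X\rangle$. Then $T_{F_n}(X_{k_0})=B_n$, and in (T2) every $y_a$ is zero.

(b) If no $x\in X$ has an independent orbit, then each $x\in X$ is killed by a non-zero polynomial in $\phi$. So the free-rank of $B_n$ is bounded.

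Let $N_n$ be the group of elements of degree less than $n$ in the kernel of the map $\Z[t]^X\to A$ induced by $\phi$. It is the kernel of $\Z^{F_n\times X}\to B_n$. The coefficients of $t^{n-1}$ in the elements of $N_n$ form an increasing sequence of subgroups of $\Z^X$, constant from some $n_0$ on. Cancelling leading terms gives
$$N_n=N_{n_0}+tN_{n_0}+\dots+t^{n-n_0}N_{n_0}\qquad(n\ge n_0).$$
So $N_n$ is generated by shifts of a fixed basis of $N_{n_0}$. Let $c$ be the sum of the $\ell^1$-norms of the elements of that basis. In the matrix of these generators, every row and every column has $\ell^1$-norm at most $c$. Take $k_0=(1+c)|X|$.

In (T2), the vector $(y_{\phi^j(x)})_{j,x}$ pairs with each generator of $N_n$ to an integer of modulus at most $c/k_0<1$. So it annihilates $N_n$, and defines the required $\xi$.

In (T1), let $z\in\Z^{F_n\times X}$ represent $b$, and let $z'\in[0,1]^{F_n\times X}$ represent $\bar b$. Then $z-z'$ is a real combination of the generators of $N_n$. Round its coefficients to integers and subtract the resulting relation from $z$. This gives a representative of $b$ with entries of modulus at most $1+c$, so $b\in T_{F_n}(X_{k_0})$.
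\end{proof}

Let $X$ be tame. By John's ellipsoid theorem, $V_n$ has a Euclidean norm such that
\begin{equation}\label{john}
\{v:\|v\|\le r^{-1/2}\}\subseteq\conv\bar\Omega_n\subseteq\{v:\|v\|\le1\}.
\end{equation}
Then $B_n(1)$ generates $B_n$, and the functional in (T2) has $\|\xi\|\le\sqrt r$. Let $\Lambda_n$ and $\m_n$ be associated with $(B_n,\theta)$ and this norm as in \S\ref{static}.

\begin{proposition}\label{sandwich}
If $X$ is tame, then $\Halg(\alpha,\theta,X)=\limsup_n|F_n|^{-1}\log\m_n$.
\end{proposition}
\begin{proof}
Fix $k\ge k_0$, and write $T=T_{F_n}(X_k)$, $Z=Z_{F_n}(X_k)$ and $K=k|F_n|$. By (T1) and \eqref{john},
\begin{equation}\label{TB}
B_n(r^{-1/2})\subseteq T\subseteq B_n(K).
\end{equation}

Let $t=(6K\sqrt r)^{-1}$. If $(b,\xi)\in\Lambda_n(t)$, then $b\in T$ and $|\xi(\bar a)|\le1/6$ for all $a\in T$, so $b\in Z$. Moreover $b$ determines $\xi$, since non-zero elements of $\Hom(B_n,\Z)$ have norm at least $1$. Hence $|\Lambda_n(t)|\le|Z|$.

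Conversely, let $b\in Z$ and $a\in\Omega_n$. The elements $a,2a,\dots,ka$ lie in $T$, so $|\theta(b,a)^j-1|\le1$ for $1\le j\le k$. This forces $\theta(b,a)=\exp(2\pi iy_a)$ with $|y_a|\le1/(6k)$. By (T2), there is $\xi$ with $(b,\xi)\in\Lambda_n(K+\sqrt r)$. Hence $|Z|\le|\Lambda_n(K+\sqrt r)|$.

By \eqref{doubling}, it follows that $\log(|T|\,|Z|)=2\log\m_n+O(\log K)$, and $\log K=o(|F_n|)$.
\end{proof}

\section{Bridge Theorem}\label{bridge}

By \eqref{KS} and Lemma~\ref{tame}, Theorem~\ref{BT} follows from the next two propositions.

\begin{proposition}\label{BTtame}
If $X\in\mathcal P(A)$ is tame, then
$$\hT(\alpha^\theta,X)=\limsup_n\frac{\log\m_n}{|F_n|}=\Halg(\alpha,\theta,X).$$
\end{proposition}
\begin{proof}
The second equality is Proposition~\ref{sandwich}.

Let $\delta\in(0,1)$. Multiply the norm of $V_n$ by $\delta/C$, with $C$ as in Proposition~\ref{upper}. Then $\Omega_n$ lies in the ball of radius $\delta/C$, and $\m_n$ changes by a factor bounded in terms of $r$ and $\delta$. Hence
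\begin{equation}\label{up}
\rcp(\Omega_n,\delta)\le C(r,\delta)\,\m_n .
\end{equation}

For the reverse inequality, fix $\eps>0$. Divide $\T$ into $k_0$ half-open arcs of equal length, one of them centered at $1$. Let $(\Phi,\Psi,D)$ realize $\rcp(\Omega_n,\delta)$ in $C^*(B_n,\theta)$, with error measure $\nu$. For $a\in\Omega_n$ we have $\int\operatorname{Re}\chi(a)\,d\nu\ge1-\delta$. So $\chi(a)$ lies outside the central arc with probability at most
$$\frac{\delta}{1-\cos(\pi/k_0)}.$$
Choose $\delta$, depending only on $\eps$ and $k_0$, so small that the arc containing $\chi(a)$ is a random variable of Shannon entropy at most $\eps$.

The family of these random variables, for $a\in\Omega_n$, has entropy at most $\eps|\Omega_n|\le\eps|X||F_n|$. Hence it is constant on a set $E\subseteq\widehat{B_n}$ with $\nu(E)\ge\exp(-\eps|X||F_n|)$. The ratio of two characters in $E$ satisfies the hypothesis of (T2). So $E$ lies in a translate of $\{\e(\xi):\|\xi\|\le\sqrt r\}$, and is covered by a number of translates of $\mathcal U$ that depends only on $r$. Proposition~\ref{lower} now gives
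\begin{equation}\label{low}
\m_n\exp(-\eps|X||F_n|)\lesssim\rcp(\Omega_n,\delta).
\end{equation}
As $\eps$ is arbitrary, \eqref{up} and \eqref{low} prove the first equality.
\end{proof}

\begin{proposition}
Let $S=\N$ and $\phi=\alpha(1)$. If some $x\in X$ has a linearly independent orbit, then $\hT(\alpha^\theta,X)=\Halg(\alpha,\theta,X)=\infty$.
\end{proposition}
\begin{proof}
We have $|T_{F_n}(X_k)|\ge(2k+1)^n$, so $\Halg(\alpha,\theta,X)=\infty$.

Put $a_j=\phi^j(x)$. The unitaries $U_j=u_{a_j}\otimes\bar u_{a_j}$ commute, and the monomials in them are orthonormal. Let $f$ be a strictly positive trigonometric polynomial on $\T$ of mean $1$, and let $p=\prod_{j<n}f(U_j)$. Then $p\ge0$, $\tau(p)=1$ and
$$\kappa_p(\chi,\chi')=\prod_{j<n}g\big(\chi(a_j)\chi'(a_j)\big),\qquad\text{where }\ g(z)=\int_\T f(y)f(zy)\,dy>0 .$$
Let $\nu$ be the error measure of an approximation realizing $\rcp(\Omega_n,\delta)$. Under $\nu\times\bar\nu$, the variable $\chi(a_j)\chi'(a_j)$ has mean at least $(1-\delta)^2$. As $\log g$ is continuous, the mean of $\log g(\chi(a_j)\chi'(a_j))$ is at least $\log g(1)-1$ once $\delta$ is small in terms of $f$. Lemma~\ref{twirl}(b) and Jensen's inequality give
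$$2\log\rcp(\Omega_n,\delta)\ge\int\log\kappa_p\,d(\nu\times\bar\nu)\ge n(\log g(1)-1).$$
Since $g(1)=\|f\|_2^2$ can be arbitrarily large, $\hT(\alpha^\theta,X)=\infty$.
\end{proof}

\section{Computing the entropy}\label{comp}

\subsection{Noncommutative toral automorphisms}

Let $M\in\mathrm{GL}_d(\Z)$ preserve an alternating bicharacter $\theta$ on $\Z^d$, and let $\alpha$ be the action of $\N$ that it generates. In this subsection the constants in $\lesssim$ and $\asymp$ may depend on $M$, $\theta$ and $X$.

Every $X\in\mathcal P(\Z^d)$ is tame by Lemma~\ref{tame}(b). For all $X$ containing the standard basis we have $B_n=\Z^d$, and the sets $\conv\bar\Omega_n$ agree up to bounded dilation. So $\m_n$ is independent of such an $X$ up to a bounded factor. By \eqref{TB}, the growth rate of $|B_n(1)|$ is $\halg(\alpha)$. By \cite{P}, this is the entropy $\sum_i\log^+|\lambda_i|$ of the classical toral automorphism, where the $\lambda_i$ are the eigenvalues of $M$. Proposition~\ref{BTtame} therefore gives:

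\begin{corollary}\label{tori}
With $X$ consisting of $0$ and the standard basis vectors with both signs,
$$\hT(\alpha^\theta)=\limsup_n\frac{\log\m_n}n=\frac12\sum_{i=1}^d\log^+|\lambda_i|+\limsup_n\frac{\log|\Lambda_n(1)|}{2n}.$$
\end{corollary}

For $d=2$ the last term is governed by continued fractions.

\begin{proof}[Proof of Theorem~\ref{cat}]
Let $Q=\lambda^{n/2}$. The matrix $M^{-\lfloor n/2\rfloor}$ preserves $\Z^2$ and $\theta$, so we may apply it to $\Omega_n$ when computing $\m_n$. The resulting vectors have length $\lesssim Q$. Among them are one vector of length $\asymp Q$ close to the expanding direction of $M$, and one close to the contracting direction. So the norm in \eqref{john} becomes comparable to $|v|/Q$, and its dual to $Q|\xi|$. In particular $|B_n(1)|\asymp Q^2$.

A pair $(b,\xi)$ belongs to $\Lambda_n$ precisely when $\xi_2\in\vartheta b_1+\Z$ and $\xi_1\in-\vartheta b_2+\Z$. Hence $|\Lambda_n(1)|\asymp\Delta_\vartheta(Q)^2$, where $\Delta_\vartheta(Q)$ is the number of points in $[-1,1]^2$ of the unimodular lattice
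$$\Gamma_Q=\{(q/Q,\;Q(q\vartheta-p)):p,q\in\Z\}.$$
Therefore
\begin{equation}\label{mQ}
\m_n\asymp Q\,\Delta_\vartheta(Q).
\end{equation}
If $\vartheta$ is rational, then $\Delta_\vartheta(Q)\asymp Q$, and the entropy is $\log\lambda$.

Let $\vartheta$ be irrational, with convergents $p_k/q_k$. We use the standard facts
$$\frac1{2q_{k+1}}\le|q_k\vartheta-p_k|\le\frac1{q_{k+1}},\qquad\mu(\vartheta)=1+\limsup_k\frac{\log q_{k+1}}{\log q_k}.$$
For $q_k\le Q<q_{k+1}$, the pair $(p_k,q_k)$ gives a primitive vector of $\Gamma_Q$ in $[-1,1]^2$, of length $l\asymp\max(q_k/Q,\,Q/q_{k+1})$. The lattice lies on lines parallel to this vector at distance $1/l$ from each other, and boundedly many of them meet the square. So
\begin{equation}\label{Delta}
\Delta_\vartheta(Q)\asymp1/l\asymp\min(Q/q_k,\;q_{k+1}/Q),\qquad\m_n\asymp\min(Q^2/q_k,\;q_{k+1}).
\end{equation}
On the interval $q_k\le Q\le q_{k+1}$, the function $\log\min(Q^2/q_k,q_{k+1})/\log Q^2$ is largest at $Q^2=q_kq_{k+1}$, where it equals
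$$\frac{\log q_{k+1}}{\log q_k+\log q_{k+1}}.$$
The sequence $Q^2=\lambda^n$ comes within a factor $\lambda$ of each of these points. So $\limsup_n\log\m_n/(n\log\lambda)=1-1/\mu(\vartheta)$, and Corollary~\ref{tori} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tensor}]
We choose the continued fractions of $\vartheta_1$ and $\vartheta_2$ with all partial quotients equal to $1$, except at some exceptional indices $k$, where we arrange that $q_{k+1}\ge q_k^k$. Insert the exceptional indices alternately in the two expansions, each so late that its interval $[q_k,q_{k+1}]$ lies to the right of all earlier exceptional intervals. Then $\mu(\vartheta_1)=\mu(\vartheta_2)=\infty$, so both automorphisms have entropy $\log\lambda$.

Their tensor product is induced by $M\oplus M$ on $\Z^4$. As in \eqref{mQ},
$$\m_n\asymp Q^2\Delta_{\vartheta_1}(Q)\Delta_{\vartheta_2}(Q).$$
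At a non-exceptional index $q_{k+1}\le2q_k$. So, by \eqref{Delta}, for every $Q$ one of the two factors $\Delta_{\vartheta_i}(Q)$ is $\asymp1$ and the other is $\lesssim Q$. Moreover $\Delta_{\vartheta_1}(Q)=Q^{1-o(1)}$ along a subsequence. By Corollary~\ref{tori}, the entropy is $\frac32\log\lambda$.
\end{proof}

\begin{remark}
Let $\vartheta$ be irrational.
\begin{enumerate}[(a)]
\item By \eqref{Delta}, $\m_n\asymp Q$ when $Q\asymp q_k$. In view of \eqref{up}, the upper limit in Voiculescu's definition is not a limit when $\mu(\vartheta)>2$ and $\delta$ is small.
\item The automorphism $\alpha_{M,\vartheta}$ acts as $M$ on $K_1(A_\vartheta)=\Z^2$. So, unless $\vartheta$ is a Liouville number, its entropy is smaller than the logarithm of its spectral radius on $K_1$. For homeomorphisms of the ordinary $2$-torus this cannot happen, by Manning's inequality.
\end{enumerate}
\end{remark}

\subsection{Actions on torsion groups}

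\begin{example}[Binary shifts]
Let $A=\bigoplus_\Z\F_2$, with basis $(e_i)$ and the shift automorphism. A sequence $(x_j)_{j\ge0}$ in $\F_2$ with $x_0=0$ defines the invariant bicharacter $\theta(e_i,e_j)=(-1)^{x_{|i-j|}}$. Let $d_n$ be the nullity over $\F_2$ of the matrix $(x_{|i-j|})_{0\le i,j<n}$. Apply Proposition~\ref{BTtame} to the subgroups $X$ spanned by intervals of basis vectors. It shows that the binary shift has topological entropy
$$\frac{\log2}2\Big(1+\limsup_n\frac{d_n}n\Big).$$
\end{example}

Now let $G$ be a countably infinite amenable group acting on $A$. Call an invariant bicharacter $\theta$ \emph{local} if, for all $a,b\in A$, we have $\theta(a,\alpha(g)(b))=1$ for all but finitely many $g\in G$. In this case the approximate center can be replaced by the true one.

\begin{corollary}
Let $A$ be torsion and finitely generated as a $\Z[G]$-module. Let $\theta$ be local, and put $R=\rad\theta$. Then every quantization satisfies
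$$\hT(\alpha^\theta)=\ent(\alpha_R)+\tfrac12\ent(\alpha_{A/R}),$$
where $\alpha_R$ and $\alpha_{A/R}$ are the induced actions.
\end{corollary}
\begin{proof}
The finite subgroups $X$ that generate the module $A$ are cofinal in $\mathcal P(A)$. Fix one, and a finite $E\subseteq G$ such that $\theta(X,\alpha(g)(X))=1$ for $g\notin E$. For $b\in Z_F(X)$, the character $\theta(b,\cdot)$ is trivial on $\alpha(g)(X)$ unless $g\in FE\setminus F$. So $R\cap T_F(X)$ has index at most $|X|^{|FE\setminus F|}$ in $Z_F(X)$.

The quotient $T_F(X)/(R\cap T_F(X))$ is the trajectory of the image of $X$ in $A/R$. By \cite[\S4]{DFG}, a finite generating subgroup computes $\ent$. Hence $|Z_{F_n}(X)|$ has growth rate $\ent(\alpha)-\ent(\alpha_{A/R})$, and
$$\Halg(\alpha,\theta,X)=\ent(\alpha)-\tfrac12\ent(\alpha_{A/R}).$$
The result follows from Proposition~\ref{BTtame} and the Addition Theorem $\ent(\alpha)=\ent(\alpha_R)+\ent(\alpha_{A/R})$ of \cite[Theorem 1.1]{DFG}.
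\end{proof}

\section{Final comments and open questions}

Theorem~\ref{BT} does not cover a general amenable monoid acting on a non-torsion group. There the free-rank of $B_n$ can be unbounded while the entropy is finite, and we have no useful control of the constants in Lemma~\ref{rational} as $r$ grows. For $\theta=1$, the corresponding Bridge Theorem is that of \cite{DGV}.

\begin{conjecture}[Bridge Theorem]
The equality $\hT(\alpha^\theta)=\halg(\alpha,\theta)$ holds for every quantized action of $\N^d$ on an abelian group, with $(F_n)$ the sequence of cubes.
\end{conjecture}

In higher dimension, Corollary~\ref{tori} reduces the entropy to a problem in the geometry of numbers. Theorem~\ref{cat} suggests the typical answer.

\begin{question}
Let $M\in\mathrm{Sp}_{2g}(\Z)$, and let $\theta=\exp(2\pi i\vartheta\,\omega)$, where $\omega$ is the standard symplectic form. Is the entropy equal to half the classical one for almost every $\vartheta$?
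\end{question}

Our lower bound uses an approximation only through the numbers $\tau(u_a^*\Psi\Phi(u_a))$, so it does not need closeness in the operator norm.

\begin{question}
Does the formula of Theorem~\ref{cat} also give Voiculescu's tracial approximation entropies \cite{Vo} of $\alpha_{M,\vartheta}$, viewed as an automorphism of the hyperfinite $\mathrm{II}_1$ factor for irrational $\vartheta$?
\end{question}

\end{document}
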